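\documentclass[11pt,letterpaper]{article}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{float}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\floatstyle{ruled}
\newfloat{algorithm}{t}{loa}
\floatname{algorithm}{Algorithm}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mean}{\mathbf{E}}
\DeclareMathOperator{\prob}{\mathbf{P}}

\title{Optimally Sparse Sums of Positive Semidefinite Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

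\begin{document}
\maketitle

\begin{abstract}
De Carli Silva, Harvey and Sato proved that every sum of $n\times n$ positive semidefinite matrices can be approximated within a factor $1+\eps$ by reweighting $O(n/\eps^2)$ of its terms. For many families of matrices, far fewer terms suffice. We determine the number of terms needed for the weighted sums of any given family, up to absolute constant factors in the size and in $\eps$. The answer is a shattering dimension of the family. It is attained in polynomial time by a semidefinite program with a random objective.

We also give a deterministic algorithm that uses $O(\tau\log(2n/\tau)/\eps^2)$ terms, where $\tau\le n$ is the sum of the norms of the normalized matrices. Neither its size bound nor its time bound exceeds that of the original theorem.

As an application, every weighted Cayley graph on a finite group $\Gamma$ has a spectral sparsifier with $O(\log|\Gamma|/\eps^2)$ generators. This was known for abelian groups, while the bound for general groups was $O(\log^4|\Gamma|/\eps^2)$.
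\end{abstract}

\section{Introduction}

The Laplacian of a graph is a sum of positive semidefinite matrices, one for each edge. A \emph{spectral sparsifier}~\cite{ST} approximates this sum by reweighting a few of its terms. De Carli Silva, Harvey and Sato~\cite{CHS} studied the same task for arbitrary summands.

\begin{problem}\label{prob}
The input is a family $\Bcal=(B_1,\dots,B_m)$ of $n\times n$ positive semidefinite matrices with sum $B\neq0$, and a number $\eps\in(0,1)$. Find $y\in\R^m_+$ with few nonzero entries such that
\[
B~\preceq~\sum_i y_iB_i~\preceq~(1+\eps)B.
\]
\end{problem}

Batson, Spielman and Srivastava~\cite{BSS} showed that $O(n/\eps^2)$ nonzero entries suffice for matrices of rank one. The main theorem of~\cite{CHS} gives this bound for all ranks, by a deterministic algorithm with running time $O(mn^3/\eps^2)$. Later work found faster algorithms~\cite{ALO,LS}, a proof by convex geometry~\cite{RR}, and extensions to other cones~\cite{Saunderson}. The bound remained $O(n/\eps^2)$, as it is optimal in the worst case.

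For a particular family, however, this bound may be very weak. The Laplacian of a Cayley graph is a sum of at most $n$ matrices, one for each generator, so the theorem says nothing about it.

One way to do better is to use the parameter
\[
\tau~:=~\sum_i\big\|(B^+)^{1/2}B_i(B^+)^{1/2}\big\|~\in~[1,n],
\]
where $B^+$ is the pseudoinverse and $\|\cdot\|$ is the operator norm. Random sampling and the Ahlswede--Winter inequality~\cite{AW} give $O(\tau\log(2n)/\eps^2)$ terms. If all ranks are at most $r$, repeated halving with a signing theorem of Kathuria~\cite{Kathuria} gives $O(\tau\log(2r)/\eps^2)$ terms.

The work closest to ours is that of Basu, Kothari, Liu and Meka~\cite{BKLM}, who asked for the right bound for each family. They defined a \emph{connectivity threshold} $N^*$ and showed that some subsum needs $N^*-1$ terms when $\eps=1/2$. They proved the upper bound $O(N^*\log n\log m/\eps^2)$, and asked whether a result without logarithmic factors is possible. For diagonal $0/1$ matrices, Brakensiek and Guruswami~\cite{BG} characterized the optimal size up to polylogarithmic factors. Khanna, Putterman and Sudan~\cite{KPS} extended that theory to non-negative real-valued codes.

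We give a characterization, for the weighted sums of an arbitrary family, that loses only absolute constants.

\subsection{Our Results}

All results hold for real symmetric matrices and for complex Hermitian matrices. Our parameter is a multiplicative version of the fat-shattering dimension of Kearns and Schapire~\cite{KS}.

\begin{definition}\label{def:shatter}
Let $\eta>0$. A set $S\subseteq[m]$ is \emph{$\eta$-shattered} if there are numbers $a_i>0$, $i\in S$, such that for every $J\subseteq S$ some matrix $X_J\succeq0$ satisfies
\[
\Tr(X_JB_i)=\begin{cases}(1+\eta)a_i&\text{if }i\in J,\\ a_i&\text{if }i\in S\setminus J.\end{cases}
\]
The largest size of an $\eta$-shattered set is denoted by $d_\eta(\Bcal)$.
\end{definition}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that Problem~\ref{prob} always has a solution with at most
\[
C\cdot d_{\eps/C}(\Bcal)
\]
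nonzero entries. A randomized algorithm with expected polynomial running time finds such a solution with probability at least $1/2$.
\end{theorem}

There is no further dependence on $n$, $m$ or $\eps$. To state the matching lower bound, let $s_\eps(\Bcal)$ be the least $s$ such that, for every $w\in\R^m_+$, the instance $(w_1B_1,\dots,w_mB_m)$ has a solution with at most $s$ nonzero entries.

\begin{theorem}\label{thm:char}
For every family $\Bcal$ and every $\eps\in(0,1)$,
\[
\tfrac12\,d_{2\eps}(\Bcal)~\le~s_\eps(\Bcal)~\le~C\cdot d_{\eps/C}(\Bcal).
\]
\end{theorem}

The upper bound follows from Theorem~\ref{thm:main}, since reweighting cannot increase $d_\eta$. The lower bound is proved in Appendix~\ref{app:opt}. Thus the algorithm uses at most $2C\,s_{\eps/(2C)}(\Bcal)$ terms. Up to constants, it matches \emph{every} bound that is valid for the weighted sums of $\Bcal$, including $O(n/\eps^2)$.

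Our second algorithm gives an explicit bound, and it keeps the determinism and speed of~\cite{CHS}.

\begin{theorem}\label{thm:det}
A deterministic algorithm solves Problem~\ref{prob} with at most
\[
T=O\Big(\frac{\tau}{\eps^2}\log\frac{2n}{\tau}\Big)
\]
nonzero entries, in time $O(mn^3+mn^2T)$.
\end{theorem}

Since $\tau\ln(2n/\tau)\le n$, this contains the main theorem of~\cite{CHS}. Since $\operatorname{rank}(B)\le r\tau$ and $n$ may be replaced by $\operatorname{rank}(B)$, it also contains both bounds in terms of $\tau$ quoted above. For constant $\eps$, its dependence on $\tau$ and $n$ is optimal (Appendix~\ref{app:opt}).

\subsection{Applications}

To apply Theorem~\ref{thm:main}, one only has to show that shattered sets are small. The following corollaries are proved in this way in Appendix~\ref{app:app}.

\paragraph{Sparsifiers of Cayley graphs.}
Let $\Gamma$ be a finite group. For $s\in\Gamma$, let $L_s:=\sum_{g\in\Gamma}(e_g-e_{gs})(e_g-e_{gs})^T$. The Cayley graph with generator weights $w\in\R_+^\Gamma$ has Laplacian $L(w):=\sum_sw_sL_s$.

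\begin{corollary}\label{cor:cayley}
For every finite group $\Gamma$, every $w\in\R^\Gamma_+$ and every $\eps\in(0,1)$, there is $w'\in\R^\Gamma_+$, supported on $O(\log|\Gamma|/\eps^2)$ elements of the support of $w$, such that
\[
L(w)~\preceq~L(w')~\preceq~(1+\eps)L(w).
\]
It can be found in randomized time polynomial in $|\Gamma|$ and $1/\eps$.
\end{corollary}

The earlier bound for general groups was $O(\log^4|\Gamma|/\eps^2)$ for unweighted graphs~\cite{BKLM,HLMPZ}. Basu, Kothari, Meka and Tudose~\cite{BKMT} proved the corollary for abelian groups, combining the method of~\cite{RR} with a symmetry of the characters. The factor $\log|\Gamma|$ is necessary, as the standard generators of $\mathbb Z_2^q$ show.

\paragraph{Sparsifiers of Pauli Hamiltonians.}
A \emph{Pauli string} on $q$ qubits is, up to sign, a tensor product of $q$ matrices, each of which is the $2\times2$ identity or a Pauli matrix. Here $n=2^q$.

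\begin{corollary}\label{cor:pauli}
If $B_i=w_i(I-P_i)$, where $w_i\ge0$ and the $P_i$ are Pauli strings on $q$ qubits, then Problem~\ref{prob} has a solution with $O(q/\eps^2)$ nonzero entries.
\end{corollary}

\section{Preliminaries}

We write $\ip XY:=\Tr(XY)$. Inequalities between vectors are coordinatewise, and $f^+$ is the positive part of a vector $f$.

We may discard zero matrices, restrict to the range of $B$, and replace $B_i$ by $B^{-1/2}B_iB^{-1/2}$. This takes time $O(mn^3)$ and does not affect $d_\eta$, $\tau$ or the solutions. So in Sections~\ref{sec:random} and~\ref{sec:det} we assume that $B=I$ and that all $B_i\ne0$. Running times count operations on real numbers. A spectral decomposition, together with the solution of one monotone scalar equation in the eigenvalues, is charged $O(n^3)$.

For $U\subseteq[m]$, let $P_U\colon\R^m\to\R^U$ be the coordinate projection, and write $f_U:=P_Uf$. For a nonempty compact convex set $K\subseteq\R^m$, define
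\[
v_U(K):=\vol_{|U|}(P_UK),\qquad V_j(K):=\sum_{|U|=j}v_U(K),\qquad W(K):=\sum_{j\ge0}V_j(K),
\]
where $v_\emptyset(K):=1$. The $V_j$ are the $\ell_1$-intrinsic volumes of Leinster~\cite{Leinster}. They are monotone under inclusion, and $W(\lambda K)=\sum_j\lambda^jV_j(K)$ for $\lambda>0$.

If $i\in U$, adding the segment $[0,be_i]$ to $K$ increases $v_U$ by $b\,v_{U\setminus\{i\}}(K)$. Hence it multiplies $W$ by at most $1+b$, and for all $b\in\R^m_+$,
\begin{equation}\label{eq:box}
W\Big(K+\prod_i[0,b_i]\Big)~\le~e^{\sum_ib_i}\,W(K).
\end{equation}
The Rogers--Shephard inequality~\cite{RS} states that $\vol(D-D)\le\binom{2j}{j}\vol(D)$ for compact convex $D\subseteq\R^j$. Applying it to each projection gives
\begin{equation}\label{eq:rs}
W(K-K)~\le~W(4K).
\end{equation}

The \emph{VC dimension} of a finite set system $\Hcal$ is the largest size of a set $S$ with $\{J\cap S:J\in\Hcal\}=2^S$.

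\begin{lemma}[Haussler, Littlestone and Warmuth~\cite{HLW}]\label{lem:hlw}
If $\Hcal$ has VC dimension at most $k$, then there are at most $k|\Hcal|$ pairs $(J,i)$ with $i\notin J$ and $J,\,J\cup\{i\}\in\Hcal$.
\end{lemma}

\section{Solving Problem~\ref{prob} by a Random Objective}\label{sec:random}

In this section we prove Theorem~\ref{thm:main}. For a positive integer $k$, set
\[
C:=4\cdot10^5,\qquad\eta:=\eps/C,\qquad R:=Ck/2.
\]
Let $c_1,\dots,c_m$ be independent exponential random variables with mean one. The algorithm solves
\begin{equation}\label{eq:primal}
\min\Big\{\,c^Ty+\frac k\eta(\alpha+\beta)~:~(1-\alpha)I\preceq\sum_iy_iB_i\preceq(1+\beta)I,~~y\ge0,~~\alpha,\beta\ge0\,\Big\}
\end{equation}
and discards the small entries of $y$. Since $d_\eta(\Bcal)$ is unknown, it tries increasing values of $k$; see Algorithm~\ref{alg:random}.

\begin{algorithm}
\noindent\textbf{input:} Matrices $B_1,\dots,B_m\succeq0$ with sum $I$, and $\eps\in(0,1)$.

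\noindent For $k=1,2,4,\dots$, while $k<2m$:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Draw $c$, and find a feasible $(y,\alpha,\beta)$ for \eqref{eq:primal} with value within $\eta/m$ of the optimum.
\item Obtain $y'$ from $y$ by setting to zero all entries that are at most $\eta$.
\item If $y'$ has at most $R$ nonzero entries and $\alpha+\beta+\eta\le\eps/2$, return $y'/(1-\alpha-\eta)$.
\end{enumerate}
\noindent If no round succeeds, return the all-ones vector.
\caption{Sparsification by a random objective.}\label{alg:random}
\end{algorithm}

For the analysis, fix $k\ge d_\eta(\Bcal)$ and define the compact convex sets
\[
Q:=\big\{(\ip X{B_i})_{i\in[m]}~:~X\succeq0,~\Tr X\le k/\eta\big\},\qquad F:=Q-Q.
\]
Every $a\in Q$ satisfies $a\ge0$ and $\sum_ia_i\le k/\eta$. Also $0\in Q\subseteq F=-F$. As we verify below, the dual of \eqref{eq:primal} is
\begin{equation}\label{eq:dual}
\max\Big\{\sum_if_i~:~f\in F,~f\le c\Big\}.
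\end{equation}
An optimal $y$ is supported on the tight constraints $f_i=c_i$. The constraints in $U$ can all be tight only if $c_U\in P_UF$, which has probability at most $v_U(F)$. So the task is to bound volumes of coordinate projections.

\subsection{Volumes of Projections}

The quantity $W(F)$ need not be $e^{O(k)}$. We show first that it grows slowly under dilation, then that a coordinate section of $F$ is small, and finally that the part of $F$ near the origin is small. Only the first step uses Definition~\ref{def:shatter}.

\begin{lemma}\label{lem:growth}
For every $\lambda\ge1$, we have $W(\lambda Q)\le e^{5\lambda k}\,W(Q)$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq:ratio}
jV_j(Q)~\le~4kV_j(Q)+kV_{j-1}(Q)\qquad\text{for all }j\ge1.
\end{equation}
Given this, the polynomial $\omega(\lambda):=W(\lambda Q)$ satisfies $\lambda\omega'\le(4k+k\lambda)\omega$. Thus $(\ln\omega)'\le5k$ for $\lambda\ge1$, and the lemma follows.

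Fix $U$ with $|U|=j$, and put $D:=P_UQ$ and $q:=1+\eta\le2$. For $J\subseteq U$, let $M_J$ be the linear map on $\R^U$ that multiplies the coordinates in $J$ by $q$ and fixes the others. For $x\in(0,\infty)^U$, let
\[
\Hcal_x:=\{J\subseteq U:M_Jx\in D\}.
\]
If $\{J\cap S:J\in\Hcal_x\}=2^S$, then $S$ is $\eta$-shattered with $a_i=x_i$. So $\Hcal_x$ and all its subsystems have VC dimension at most $k$. Apply Lemma~\ref{lem:hlw} to $\{J\in\Hcal_x:q^{|J|}\ge\theta\}$ and integrate over $\theta>0$. This gives
\[
\sum_{i\in U}\ \sum_{J\subseteq U\setminus\{i\}}q^{|J|}\,\one\big[J,\,J\cup\{i\}\in\Hcal_x\big]~\le~k\sum_{J\subseteq U}q^{|J|}\,\one[J\in\Hcal_x].
\]
Now integrate over $x$, using $\det M_J=q^{|J|}$. With $D_i:=D\cap M_{\{i\}}^{-1}D$, the left side becomes $2^{j-1}\sum_i\vol(D_i)$ and the right side becomes $k2^j\vol(D)$. Hence
\begin{equation}\label{eq:overlap}
\sum_{i\in U}\vol(D_i)~\le~2k\vol(D).
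\end{equation}

For $\xi\in P_{U\setminus\{i\}}Q$, the fiber of $D$ over $\xi$ is an interval $[\ell,r]$ with $\ell=\ell_i(\xi)\ge0$. The fiber of $D_i$ is the possibly empty interval $[\ell,r/q]$. Since $r-\ell=q(r/q-\ell)+\eta\ell$, we get
\[
\vol(D)~\le~q\vol(D_i)+\eta\int_{P_{U\setminus\{i\}}Q}\ell_i(\xi)\,d\xi.
\]
Sum over $i\in U$ and over all $U$ of size $j$, apply \eqref{eq:overlap}, and group the integrals by $U'=U\setminus\{i\}$:
\[
jV_j(Q)~\le~4kV_j(Q)+\eta\sum_{|U'|=j-1}\int_{P_{U'}Q}\ \sum_{i\notin U'}\ell_i(\xi)\,d\xi.
\]
Given $\xi\in P_{U'}Q$, choose $a\in Q$ with $a_{U'}=\xi$. Then $\ell_i(\xi)\le a_i$ for all $i\notin U'$, so the integrand is at most $k/\eta$. This proves \eqref{eq:ratio}.
\end{proof}

For $S\subseteq[m]$, let $G_S:=\{f\in F:f_S=0\}$.

\begin{lemma}\label{lem:section}
For any $\lambda,\mu\ge1$, there is a set $S$ such that $v_S(F)>0$ and
\[
\mu^{|S|}\,W(\lambda G_S)~\le~e^{40(\lambda+\mu)k}.
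\]
\end{lemma}

\begin{proof}
If $J$ meets $S$, then $v_J(G_S)=0$. Suppose that $J$ and $S$ are disjoint. Since $\frac12F+\frac12G_S\subseteq F$, the fiber of $P_{S\cup J}F$ over any point of $\frac12P_SF$ contains a translate of $\frac12P_JG_S$. Thus
$v_S(F)\,v_J(G_S)\le2^{|S|+|J|}v_{S\cup J}(F)$. It follows that
\[
\sum_Sv_S(F)\,\mu^{|S|}\,W(\lambda G_S)~\le~\sum_{S\cap J=\emptyset}(2\mu)^{|S|}(2\lambda)^{|J|}v_{S\cup J}(F)~=~W\big(2(\lambda+\mu)F\big).
\]
By \eqref{eq:rs}, Lemma~\ref{lem:growth} and $Q\subseteq F$, the right side is at most
\[
W\big(8(\lambda+\mu)Q\big)~\le~e^{40(\lambda+\mu)k}\,W(Q)~\le~e^{40(\lambda+\mu)k}\sum_Sv_S(F).
\]
The lemma follows by averaging over $S$ with weights $v_S(F)$.
\end{proof}

Now define
\[
K:=\{f\in F:\|f\|_1\le R\},\qquad\widetilde K:=K+[0,1/m]^m.
\]
The added box will allow us to solve \eqref{eq:primal} only approximately.

\begin{lemma}\label{lem:local}
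$W(2\widetilde K)\le e^{3R/8}$.
\end{lemma}

\begin{proof}
Take $S$ from Lemma~\ref{lem:section} with $\lambda=96$ and $\mu=513$. Put $G:=G_S$ and $\delta:=1/256$. Since $K$ contains a positive multiple of $F$, we have $v_S(K)>0$. Choose a uniform point of $P_SK$, and let $Z$ be its preimage in $K$ of least Euclidean norm. Set $h_i:=\mean|Z_i|+R/m$. Then $h_i>0$ and $\sum_ih_i\le2R$.

Fix $U\subseteq[m]$, write $j:=|U|$, and define the symmetric convex set
\[
K':=\Big\{f\in K~:~\sum_{i\in U}|f_i|/h_i\le2j\Big\}.
\]
Markov's inequality gives $\prob(Z\in K')\ge1/2$. Therefore $v_S(K')\ge v_S(K)/2$.

Choose a maximal collection of points $x_1,\dots,x_p\in K$ such that the sets $P_S(x_l+\frac\delta2K')$ are pairwise disjoint. These sets lie in $(1+\frac\delta2)P_SK$, so comparing volumes gives
\[
p~\le~2(1+2/\delta)^{|S|}~=~2\cdot513^{|S|}.
\]
By maximality, for each $f\in K$ there are an index $l$ and a point $f'\in K'$ such that $f-x_l-\delta f'$ vanishes on $S$. This vector lies in $3F$, and hence in $3G$. Thus
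\begin{equation}\label{eq:cover}
K~\subseteq~\bigcup_{l=1}^p\,(x_l+\delta K'+3G).
\end{equation}

For $f\in K'$, the non-negative integers $\lfloor|f_i|/h_i\rfloor$, $i\in U$, have sum at most $2j$. There are $\binom{3j}j\le8^j$ such integer vectors and $2^j$ sign patterns. So $P_UK'$ is covered by $16^j$ translates of $\prod_{i\in U}[0,h_i]$. With $\Pi:=\prod_{i\in[m]}[0,\delta h_i+1/m]$, it follows from \eqref{eq:cover} that
\[
v_U(\widetilde K)~\le~2\cdot513^{|S|}\cdot16^{|U|}\,v_U(3G+\Pi).
\]
The sets $S$, $G$ and $\Pi$ do not depend on $U$. Multiply by $2^{|U|}$, sum over $U$, and use \eqref{eq:box}:
\[
W(2\widetilde K)~\le~2\cdot513^{|S|}\,W(96G+32\Pi)~\le~2e^{64\delta R+32}\cdot513^{|S|}\,W(96G)~\le~2e^{R/4+32+24360k}.
\]
Since $R/8=25000k$, this is at most $e^{3R/8}$.
\end{proof}

\subsection{The Semidefinite Program}

The next proof conditions on the set of tight constraints. This idea comes from the analysis of linear programs with random costs by Dyer, Frieze and McDiarmid~\cite{DFM}.

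\begin{lemma}\label{lem:dual}
With probability at least $1-2e^{-R/8}$, the program \eqref{eq:dual} has an optimal solution $f^*$ such that $\sum_if_i^*<R/2$ and fewer than $R$ indices satisfy $c_i-f^*_i\le1/m$.
\end{lemma}

\begin{proof}
Call $f$ \emph{better} than $f'$ if it has a larger coordinate sum, or the same sum and a smaller Euclidean norm. Every nonempty compact convex set has a unique best point. Let $f^*$ be the best point of $\{f\in K:f\le c\}$. This set contains $0$, so $\sum_if^*_i\ge0$.

For $U\subseteq[m]$ and $\xi\in P_UK$, let $g^U(\xi)$ be the best point of $\{f\in K:f_U=\xi\}$. If $U=\{i:f_i^*=c_i\}$, then $f^*=g^U(c_U)$. Indeed, otherwise a short step from $f^*$ towards $g^U(c_U)$ would stay feasible and give a better point.

Fix $U$ and $\xi\in P_UK$ with $\xi\ge0$, and write $g:=g^U(\xi)$. The density of $c_U$ at $\xi$ is $\prod_{i\in U}e^{-g_i^+}$. The probability that $c_i\ge g_i$ for all $i\notin U$ is $\prod_{i\notin U}e^{-g_i^+}$. The product of these two quantities is $e^{-\|g^+\|_1}$. Integrating over those $\xi$ with $\|g^+\|_1\ge R/2$ and summing over $U$, we obtain
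\[
\prob\big(\|(f^*)^+\|_1\ge R/2\big)~\le~e^{-R/2}\,W(K)~\le~e^{-R/8}
\]
by Lemma~\ref{lem:local}. Outside this event we have $\sum_if_i^*<R/2$ and
\[
\|f^*\|_1=2\|(f^*)^+\|_1-\sum_if_i^*<R.
\]
So the norm constraint defining $K$ is slack at $f^*$. By convexity, $f^*$ is then optimal for \eqref{eq:dual}.

If $c_i-f_i^*\le1/m$ for all $i\in U$, then $c_U\in P_U\widetilde K$. The density of $c_U$ is at most one. Hence the probability that this happens for some $U$ of size $R$ is at most
\[
V_R(\widetilde K)~\le~2^{-R}\,W(2\widetilde K)~\le~e^{-R/8}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first check that the output is always a solution. Since $\sum_iB_i=I$, the vector $y'$ satisfies
\[
(1-\alpha-\eta)I~\preceq~\sum_iy'_iB_i~\preceq~(1+\beta)I.
\]
If $\alpha+\beta+\eta\le\eps/2$, then $(1+\beta)/(1-\alpha-\eta)\le1+\eps$, as required.

Next we derive the dual. Attach multipliers $X,Y\succeq0$ to the lower and upper matrix constraints in \eqref{eq:primal}, and put $f_i:=\ip{X-Y}{B_i}$. Since $\Tr(X-Y)=\sum_if_i$, the Lagrangian is
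\begin{equation}\label{eq:lagrange}
\sum_if_i+\sum_iy_i(c_i-f_i)+\alpha\Big(\frac k\eta-\Tr X\Big)+\beta\Big(\frac k\eta-\Tr Y\Big).
\end{equation}
Thus the dual is \eqref{eq:dual}. The point $y=\one$, $\alpha=\beta=1$ is strictly feasible, so the two optimal values agree.

Consider the first round with $k\ge d_\eta(\Bcal)$, and suppose that the event of Lemma~\ref{lem:dual} occurs. The computed point has value at most $\sum_if_i^*+\eta/m$. Its value is also at least \eqref{eq:lagrange}, evaluated at multipliers of trace at most $k/\eta$ that represent $f^*$. Therefore
\[
\sum_iy_i(c_i-f_i^*)~\le~\eta/m.
\]
All terms are non-negative, so $y_i>\eta$ implies $c_i-f_i^*\le1/m$. Hence $y'$ has fewer than $R$ nonzero entries. Moreover $(k/\eta)(\alpha+\beta)\le R/2+1$, which gives
\[
\alpha+\beta+\eta~\le~(C/4+2)\eta~\le~\eps/2.
\]
So with probability at least $1-2e^{-R/8}\ge1/2$, the algorithm stops in this round or earlier. As $d_\eta(\Bcal)\ge1$, this round has $k<2d_\eta(\Bcal)$. The output then has at most $Ck/2\le C\,d_\eta(\Bcal)$ nonzero entries. The running time is bounded below.
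\end{proof}

\paragraph{Remark.}
The existence proof uses only that the vectors $(\ip X{B_i})_i$ form a closed convex cone in $\R_+^m$. Given any non-negative functions $g_1,\dots,g_m$ on a set, one may use instead the closed convex cone generated by the vectors $(g_i(x))_i$. So Theorem~\ref{thm:char} also holds for sums of arbitrary non-negative functions, such as the cut functions of hyperedges.

\subsection{Running Time}

There are $O(\log(2m))$ rounds. The feasible region of \eqref{eq:primal} contains the cube $[1,2]^{m+2}$. Comparison with the point $(\one,1,1)$ shows that all entries of an optimal solution are at most $(\|c\|_1+2k/\eta)/\min\{1,\min_ic_i\}$. The ellipsoid method~\cite{GLS} therefore reaches accuracy $\eta/m$ in time polynomial in $m$, $n$, $\log(1/\eps)$ and $\max_i|\ln c_i|$. Every fixed moment of the last quantity is $O(m)$, so the expected running time is polynomial.

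\section{Solving Problem~\ref{prob} by a Determinantal Barrier}\label{sec:det}

In this section we prove Theorem~\ref{thm:det}. As in~\cite{BSS,CHS}, we add one term at a time and control the two ends of the spectrum by potentials. As in~\cite{ALO}, the position of the barrier is optimized at each step. The difference lies in the potential. For Hermitian $A$, define
\[
\Psi(A):=\min_{u>\lambda_{\max}(A)}\Big\{\tau u-\ln\det\big(I-e^{A-uI}\big)\Big\}.
\]
The function of $u$ is strictly convex and tends to infinity at both ends of its domain. At its minimizer, the matrix $N(A):=(e^{uI-A}-I)^{-1}\succ0$ has trace $\tau$. Clearly $\Psi(A)\ge\tau\lambda_{\max}(A)$. Taking $e^u=1+n/\tau$ gives
\begin{equation}\label{eq:psi0}
\Psi(0)~\le~\tau\ln(1+n/\tau)+n\ln(1+\tau/n)~\le~\tau\ln(2en/\tau).
\end{equation}

We use the following form of the Golden--Thompson inequality (see~\cite{Araki} and \cite[Section~IX.3]{Bhatia}). For Hermitian $H,Y$ and every integer $l\ge1$,
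\begin{equation}\label{eq:gt}
\Tr e^{l(H+Y)}~\le~\Tr\big(e^{H/2}e^Ye^{H/2}\big)^l.
\end{equation}

\begin{lemma}\label{lem:step}
Suppose that $Y\succeq0$ or $Y\preceq0$, and that $\theta:=\ip{N(A)}{e^Y-I}<1$. Then
\[
\Psi(A+Y)~\le~\Psi(A)-\ln(1-\theta).
\]
\end{lemma}

\begin{proof}
Let $u$ be the minimizer for $A$. Put $H:=A-uI$, $M:=e^{H/2}e^Ye^{H/2}$ and $Z:=N(A)^{1/2}(e^Y-I)N(A)^{1/2}$. Since $N(A)=e^H(I-e^H)^{-1}$,
\[
I-M=(I-e^H)^{1/2}(I-Z)(I-e^H)^{1/2}.
\]
The eigenvalues of $Z$ are all non-negative or all non-positive, and their sum is $\theta<1$. In both cases $I-Z\succ0$ and $\det(I-Z)\ge1-\theta$. So $0\prec M\prec I$, and \eqref{eq:gt} gives
\[
\sum_{l\ge1}\frac{\Tr e^{l(H+Y)}}l~\le~\sum_{l\ge1}\frac{\Tr M^l}l~=~-\ln\det(I-M)~\le~-\ln\det(I-e^H)-\ln(1-\theta).
\]
The series on the left converges. Hence $u>\lambda_{\max}(A+Y)$, and the sum of the series is $-\ln\det(I-e^{A+Y-uI})$. Adding $\tau u$ to both sides proves the lemma.
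\end{proof}

\begin{algorithm}
\noindent\textbf{input:} Matrices $B_1,\dots,B_m\succeq0$ with sum $I$, and $\eps\in(0,1)$.

\noindent Set $\delta:=\eps/6$ and $T:=\lceil9\tau\ln(2en/\tau)/\delta^2\rceil$. If $T\ge m$, return the all-ones vector.

\noindent Starting from $A:=0$ and $y:=0$, repeat $T$ times:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Compute $N:=N(A)$, $N':=N(-A)$, and $b_i:=\|B_i\|+\ip{N+N'}{B_i}$ for all $i$.
\item Find $j$ with $(1+3\delta)\ip N{B_j}-(1+4\delta)\ip{N'}{B_j}\le-\delta b_j/3$.
\item Add $(\delta/b_j)B_j$ to $A$, and add $\delta/b_j$ to $y_j$.
\end{enumerate}
\noindent Return $y/\lambda_{\min}(A)$.
\caption{Sparsification by a determinantal barrier.}\label{alg:det}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Consider Algorithm~\ref{alg:det}. Since $\sum_ib_i=3\tau$, both sides of the inequality in step~2 sum to $-\delta\tau$ over all indices. So a suitable $j$ exists.

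Let $Y:=(\delta/b_j)B_j$, $p:=\ip NY$ and $p':=\ip{N'}Y$. Each of $\|Y\|$, $p$ and $p'$ is at most $\delta<1/6$. Thus $e^Y-I\preceq(1+\delta)Y$ and $I-e^{-Y}\succeq(1-\delta/2)Y$. Lemma~\ref{lem:step} gives
\begin{align*}
\Psi(A+Y)-\Psi(A)&~\le~-\ln\big(1-(1+\delta)p\big)~\le~\frac{(1+\delta)p}{1-\delta-\delta^2}~\le~(1+3\delta)p,\\
\Psi(-A-Y)-\Psi(-A)&~\le~-\ln\big(1+(1-\delta/2)p'\big)~\le~-(1-\delta)p'.
\end{align*}
Define $\Theta(A):=\Psi(A)+(1+\eps)\Psi(-A)$. Since $(1+\eps)(1-\delta)\ge1+4\delta$, the choice of $j$ implies
\[
\Theta(A+Y)-\Theta(A)~\le~(1+3\delta)p-(1+4\delta)p'~\le~-\delta^2/3.
\]
By \eqref{eq:psi0}, $\Theta(0)<3\tau\ln(2en/\tau)$. So after $T$ steps,
\[
\tau\big(\lambda_{\max}(A)-(1+\eps)\lambda_{\min}(A)\big)~\le~\Theta(A)~<~0.
\]
It follows that $\lambda_{\min}(A)>0$ and that the output is a solution with at most $T$ nonzero entries.

The preprocessing, including the norms $\|B_i\|$, takes time $O(mn^3)$. Each iteration takes time $O(n^3+mn^2)$. The loop runs only if $T<m$, so the total is $O(mn^3+mn^2T)$.
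\end{proof}

\section{Comparing the Two Algorithms}

It was observed in~\cite{CHS} that the barrier method and matrix multiplicative weights differ only in their potentials. Algorithm~\ref{alg:det} interpolates between them. The matrix $N(A)$ behaves like the resolvent $(uI-A)^{-1}$ on eigenvalues close to $u$, and like the exponential $e^{A-uI}$ on those far from $u$.

Neither of our two bounds implies the other. For Cayley graphs on $\mathbb Z_2^q$, the parameter $\tau$ can equal $q$. Then Theorem~\ref{thm:det} gives $O(q^2/\eps^2)$, whereas Theorem~\ref{thm:main} gives $O(q/\eps^2)$.

Conversely, Theorem~\ref{thm:main} is optimal for the hardest weighting of a family, and a particular weighting can be easier. Let $m=n$ and let $B_i$ be the projection onto the coordinates $i,\dots,n$. The vectors $(\ip X{B_i})_i$ are exactly the non-negative non-increasing sequences. Taking $a_i=2^{-i}$ shows that $d_\eta=n$ for $\eta\le1$. Yet $\tau=\sum_i1/i=O(\log n)$.

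We do not know whether the bound of Theorem~\ref{thm:main} can be attained in deterministic polynomial time. We have not tried to optimize the constant $C$.

\appendix

\section{Proofs of the Applications}\label{app:app}

A \emph{density matrix} is a positive semidefinite matrix with trace one. The entropy $H(\rho):=-\Tr(\rho\ln\rho)$ of an $n\times n$ density matrix is concave, is invariant under unitary conjugation, and lies in $[0,\ln n]$. The quantum Pinsker inequality states that $\Tr\rho(\ln\rho-\ln\sigma)\ge\frac12\|\rho-\sigma\|_{\mathrm{tr}}^2$, where $\|\cdot\|_{\mathrm{tr}}$ is the sum of the singular values. For these facts see~\cite[Chapter~5]{Watrous}. Comparing each of $\rho,\sigma$ with their midpoint gives
\begin{equation}\label{eq:pinsker}
H\Big(\frac{\rho+\sigma}2\Big)~\ge~\frac{H(\rho)+H(\sigma)}2+\frac18\|\rho-\sigma\|_{\mathrm{tr}}^2.
\end{equation}

We accumulate entropy one coordinate at a time, as in Nayak's bound for random access codes~\cite{Nayak}. The numbers $a_s$ of a shattered set may have very different magnitudes. The group structure lets us add up the gains from all scales.

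\begin{proposition}\label{prop:cayley}
For every finite group $\Gamma$ and every $\eta\in(0,1]$, the family $(L_s)_{s\in\Gamma}$ has $d_\eta\le512e^2\ln|\Gamma|/\eta^2$.
\end{proposition}

\begin{proof}
For $\phi\colon\Gamma\to\R$, let $\rho(\phi)$ be the matrix with $(g,h)$ entry $\phi(g^{-1}h)/|\Gamma|$. Call $\phi$ a \emph{state} if $\rho(\phi)$ is a density matrix, and then write $H(\phi):=H(\rho(\phi))$. The constant function $1$ is a state, and averages of states are states. The value $\phi(s)$ is the trace of the product of $\rho(\phi)$ with the permutation matrix $e_g\mapsto e_{gs}$. Hence
\begin{equation}\label{eq:tracenorm}
\|\rho(\phi)-\rho(\phi')\|_{\mathrm{tr}}~\ge~|\phi(s)-\phi'(s)|\qquad\text{for all }s\in\Gamma.
\end{equation}

Let $S$ be $\eta$-shattered, with $a_s$ and $X_J$ as in Definition~\ref{def:shatter}. By taking real parts we may assume that the $X_J$ are real. Define $\psi_J(s):=\ip{X_J}{L_s}$ for all $s\in\Gamma$. We claim that, for every state $\phi$ and every $t\ge0$,
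\begin{equation}\label{eq:monotone}
\phi\,e^{-t\psi_J}\text{ is a state, and }H(\phi\,e^{-t\psi_J})\ge H(\phi).
\end{equation}
Write $X_J$ as the Gram matrix of vectors $x_g$, and let $z_g$ be the concatenation of the vectors $x_{rg}$, $r\in\Gamma$. Then
\[
\psi_J(g^{-1}h)=\sum_r\|x_{rg}-x_{rh}\|^2=\|z_g-z_h\|^2.
\]
Let $\gamma$ be a standard Gaussian vector, and let $D$ be the diagonal unitary matrix with entries $\exp(\mathrm i\sqrt{2t}\,\gamma^Tz_g)$. Then $\rho(\phi\,e^{-t\psi_J})=\mean[D\rho(\phi)D^*]$. So \eqref{eq:monotone} follows from concavity and unitary invariance.

Rescale all $X_J$ and $a_s$ by a common factor so that every $a_s\le1/8$. The sets
\[
S_j:=\{s\in S:1/8<2^ja_s\le1/4\},\qquad j\ge1,
\]
partition $S$. Starting from $\phi_0:=1$, define the states
\[
\phi_{j,J}:=\phi_{j-1}\,e^{-2^j\psi_J}\quad(J\subseteq S_j),\qquad\phi_j:=2^{-|S_j|}\sum_{J\subseteq S_j}\phi_{j,J}.
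\]

Fix $s\in S_j$ and put $x:=2^ja_s$. Since $\psi_J(s)\le2a_s$ for all $J\subseteq S$,
\[
\phi_{j-1}(s)~\ge~\exp\Big(-2a_s\sum_{l=1}^{j-1}2^l\Big)~\ge~e^{-2x}~\ge~e^{-1/2}.
\]
The value $\phi_{j,J}(s)$ depends on $J$ only through whether $s\in J$. Its two values differ by
\[
\phi_{j-1}(s)\big(e^{-x}-e^{-(1+\eta)x}\big)~\ge~e^{-1/2}\,\eta x\,e^{-2x}~\ge~\frac\eta{8e}.
\]

Form $\phi_j$ from the states $\phi_{j,J}$ by averaging over the membership of one element $s\in S_j$ at a time. Any two states averaged at the step for $s$ differ at $s$ by at least $\eta/(8e)$. By \eqref{eq:pinsker} and \eqref{eq:tracenorm}, this step raises the mean entropy by at least $\eta^2/(512e^2)$. By \eqref{eq:monotone}, the initial mean entropy is at least $H(\phi_{j-1})$. Thus
\[
H(\phi_j)~\ge~H(\phi_{j-1})+\frac{\eta^2|S_j|}{512e^2}.
\]
Summing over $j$ gives $\eta^2|S|/(512e^2)\le\ln|\Gamma|$.
\end{proof}

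\begin{proof}[Proof of Corollary~\ref{cor:cayley}]
Apply Theorem~\ref{thm:main} to the matrices $w_sL_s$, and set $w'_s:=y_sw_s$. Proposition~\ref{prop:cayley} bounds the size of the support.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pauli}]
After merging terms, assume that the $P_i$ are distinct. They generate a group $\Gamma$ of order at most $4^{q+1}$. Apply Corollary~\ref{cor:cayley} with weight $w_i/2$ on $P_i$. We have $L_s=2I-\pi(s)-\pi(s)^*$, where $\pi$ is the right regular representation. This representation contains every irreducible one, so the two matrix inequalities remain true for every unitary representation $\pi$. In the defining representation, $2I-P_i-P_i^*=2(I-P_i)$.
\end{proof}

\section{Optimality of the Bounds}\label{app:opt}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:char}]
Let $S$ be $2\eps$-shattered. Put $w_i:=1/a_i$ for $i\in S$ and $w_i:=0$ otherwise. Let $y$ solve the weighted instance, and write $B:=\sum_iw_iB_i$ and $B':=\sum_iy_iw_iB_i$. For $J:=\{i\in S:y_i=0\}$, we have $\ip{X_J}{B'}=\ip{X_\emptyset}{B'}$. Therefore
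\[
|S|+2\eps|J|~=~\ip{X_J}B~\le~\ip{X_J}{B'}~=~\ip{X_\emptyset}{B'}~\le~(1+\eps)\ip{X_\emptyset}B~=~(1+\eps)|S|.
\]
So $|J|\le|S|/2$, and $y$ has at least $|S|/2$ nonzero entries.
\end{proof}

\begin{proposition}
For all positive integers $\ell$ and $k$, there is an instance with $n=\ell2^k$ and $\ell\le\tau\le2\ell$ for which every solution with $\eps=1/2$ has at least $\ell k/2=\Omega(\tau\log(2n/\tau))$ nonzero entries.
\end{proposition}

\begin{proof}
Index the coordinates of $\R^{2^k}$ by the sets $J\subseteq[k]$. For $i\in[k]$, let $B_i$ be the diagonal matrix whose entry at $J$ is $2$ if $i\in J$ and $1$ otherwise. Then $B\succeq kI$ and $\|B_i\|=2$, so $1\le\tau\le2$. The set $[k]$ is $1$-shattered with all $a_i=1$. By the preceding proof, every solution has at least $k/2$ nonzero entries. Now place $\ell$ copies of this family on orthogonal subspaces.
\end{proof}

\end{document}
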